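\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{On the damping of a piston in an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A piston separates two collisionless gases in a closed cylinder, and all
reflections are elastic. Whether the reversible kinetic equations of this
system bring the piston to rest has been an open question. We prove that
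they do near every equilibrium which satisfies a Penrose-type condition
and the customary velocity cutoffs, for perturbations in a Gevrey class of
order $\sigma<2$. The piston converges like $\exp(-ct^{1/\sigma})$, both
gases scatter to free motion, and the final position obeys the adiabatic
law up to a quadratic error. The result covers the hydrodynamic equations
of Chernov, Lebowitz and Sinai, as well as pistons of positive macroscopic
mass. The proof measures regularity along the scaling symmetry of the
problem, and controls the echoes produced by infinitely many recollisions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent{\bf Keywords.} Adiabatic piston; ideal gas; free boundary; phase
mixing; Landau damping.

\noindent{\bf AMS Subject Classification.} 35B40 (35Q83, 35R35, 82C40).

\bigskip

A piston released between two gases is expected to oscillate for a while,
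and then to stop at a place where the pressures agree. If the gases are
ideal and the container is closed, nothing in the equations dissipates, and
every particle deflected by the piston comes back to it again and again.
Damping is nevertheless observed in simulations. The nonlinear stability
theory available so far \cite{CCL} shows that the piston stays near its
initial position; it does not show that the piston stops.

Here we prove that it stops, for all small and sufficiently smooth
perturbations of a linearly stable equilibrium with velocity cutoffs.

Section \ref{sec:intro} reviews the problem, and Section \ref{sec:main}
contains the statement (Theorem \ref{thmmain}) together with comments. The
linearized problem is treated in Section \ref{sec:linear}, and the local
theory in Section \ref{sec:local}. In Section \ref{sec:norms} we set up our
norms and a bootstrap hypothesis on all the derivatives of the trajectory of
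the piston. Sections \ref{sec:decay}, \ref{sec:echo} and \ref{sec:high}
improve this hypothesis for derivatives of low, intermediate and high
order, by three different mechanisms. The theorem is deduced in Sections
\ref{sec:global} and \ref{sec:conv}, and Section \ref{sec:beyond} lists
some questions which remain.

\section{Introduction to the piston problem}\label{sec:intro}

\subsection{Origin}

An insulated cylinder is divided into two chambers by a rigid piston, which
is first clamped and then set free. Predicting what follows is the
\emph{adiabatic piston problem}; see Lieb \cite{Lieb} and the survey
\cite{CLS}. One expects a fast relaxation to mechanical equilibrium, in
which the pressures become equal, and then a much slower exchange of heat,
driven by fluctuations. Only the first stage survives in the macroscopic
limit, and it is the subject of this paper.

For ideal gases, closed macroscopic equations were proposed by Lebowitz,
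Piasecki and Sinai \cite{LPS}. Chernov, Lebowitz and Sinai \cite{CLS}
derived a version of them, in which the mass of the piston is negligible
compared with that of the gas, from the particle dynamics. Their derivation
holds as long as each particle has met the piston at most twice, and they
left open what happens later, in particular as $t\to\infty$. Gruber, Pache
and Lesne \cite{GPL,GP} studied the regime in which the two masses are
comparable. Their simulations show damped oscillations. It is pointed out
in \cite{GP} that the origin of this damping in a Hamiltonian system is not
well understood, and that the prediction of the final state is open.

\subsection{Conceptual difficulties}

{\bf (i)} The equations are reversible and preserve the entropy of each
gas. The gas can relax only weakly, by phase mixing, while its velocity
derivatives grow without bound.

{\bf (ii)} Recollisions are not a small correction. They are of the same
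order as the direct friction, and they can make an equilibrium unstable
\cite{CL,CCL}.

{\bf (iii)} A motion of the piston can undo the mixing of an earlier
disturbance, and so produce a delayed pulse of pressure. This is the
analogue of a plasma echo. Here, however, the force on a particle is a
sequence of impulses, which couples all spatial Fourier modes. For a
massless piston there is moreover no smoothing at all between the gas and
the velocity of the boundary.

\subsection{Previous mathematical results}

The closest work is that of Caglioti, Chernov and Lebowitz \cite{CCL}, on
the massless piston. They prove Lyapunov stability, in a weighted $L^1$
norm, of equilibria which are nonincreasing functions of the speed. They
also derive the dispersion relation of symmetric equilibria, and exhibit
linearly unstable ones. Solvability of the equations for piecewise smooth
data is discussed in \cite{CLS}.

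Convergence is known in models which have a way to get rid of information.
A body in an unbounded collisionless gas relaxes at an algebraic rate,
because deflected particles escape; see Caprino, Marchioro and Pulvirenti
\cite{CMP}, Chen and Strauss \cite{CS}, and Koike \cite{Koike} for a
half-space. Recently Chang, Duan and Liu \cite{CDL} proved exponential
relaxation of a piston coupled to the Boltzmann equation with diffuse
reflection. We know of no earlier proof of asymptotic stability for the
closed, elastic and collisionless system.

For the Vlasov--Poisson equation on the torus, nonlinear relaxation by phase
mixing was established by Mouhot and Villani \cite{MV}. The regularity was
lowered, and the proof simplified, in \cite{BMM,GNR,IPWW}. These theorems
concern a mean-field force and no boundary, and do not apply to the piston.
The techniques that we share with them are identified in Subsection
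\ref{sub:ingredients}.

\section{Main result}\label{sec:main}

\subsection{Modelling}

The cylinder has length $1$, and the piston has position $X(t)$ and mass
$M\geq0$. The left and right chambers have lengths $\ell_-=X$ and
$\ell_+=1-X$. In each chamber, positions and velocities are measured from
the fixed wall towards the piston. We drop the index $\pm$ from statements
which apply to either chamber. The density $f(t,x,v)$, defined for
$0\leq x\leq\ell(t)$ and $v\in\R$, satisfies
\begin{equation}\label{gas}
\begin{gathered}
\pa_tf+v\,\pa_xf=0,\\
f(t,0,v)=f(t,0,-v),\qquad f(t,\ell,\ell'+u)=f(t,\ell,\ell'-u).
\end{gathered}
\end{equation}
The piston obeys Newton's law
\begin{equation}\label{newton}
MX''=P_--P_++E,\qquad P(t)=2\int_0^\infty u^2f(t,\ell,\ell'+u)\,du,
\end{equation}
where $E(t)$ is an external force, which will act only for $t\leq1$. For
$M=0$ and $E=0$ these are the equations (H1)--(H4) of \cite{CLS,CCL}. A
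\emph{smooth solution} is one which is $C^\infty$ up to the boundary and
has bounded velocity support on bounded time intervals.

For $\sigma>1$ and $\lambda>0$ we use the Gevrey norm
\[
[\varphi]_{\sigma,\lambda}=\sup_\alpha
\frac{\lambda^{|\alpha|}}{|\alpha|!^\sigma}\,\|\pa^\alpha\varphi\|_{L^\infty}.
\]
An \emph{equilibrium} consists of a position $X_0\in(0,1)$ and two even
profiles $\mu_\pm(v)\geq0$ with the same pressure
$P_0=2\int_0^\infty v^2\mu_\pm\,dv>0$. We write $l_-=X_0$, $l_+=1-X_0$, and
assume that for some $0<v_1<v_2$,
\begin{equation}\label{cutoff}
[\mu]_{\sigma,\lambda}<\infty,\qquad
\mu\text{ is constant on }[0,v_1],\qquad \mu=0\text{ on }[v_2,\infty).
\end{equation}
If the constant is zero, this is the velocity cutoff of \cite{LPS,CLS}.

The piston is clamped until time $0$:
\begin{equation}\label{past}
X(t)=X_0,\qquad f(t,x,v)=\mu(v)+\varphi(x-vt,v)\qquad(t\leq0).
\end{equation}
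Here the perturbation $\varphi$ is $2l$-periodic in $x$, satisfies
$\varphi(-x,-v)=\varphi(x,v)$, and is supported in $v_1\leq|v|\leq v_2$.
The first two conditions just express reflection at two fixed walls. The
force $E$ is smooth on $\R$, coincides for $t\leq0$ with the force
$P_+-P_-$ exerted by the clamp, and vanishes for $t\geq1$. We call such
$(\varphi_\pm,E)$ \emph{admissible data}. This formulation takes care of
the compatibility conditions at $t=0$. It includes the classical experiment,
in which two homogeneous gases have slightly different pressures and the
clamp is removed smoothly. It also includes the unforced Cauchy problem
($E=0$ for $t\geq0$) for perturbations which vanish near the piston.

\subsection{Linear stability}

To a profile $m$ and a length $l$ we associate a friction coefficient and a
memory kernel:
\begin{equation}\label{kernel}
\gamma[m]=-2\int_0^\infty u^2m'\,du,\qquad
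K[m,l](r)=\frac4{r^2}\sum_{k\geq1}(u^4m')'\Big|_{u=2kl/r}\quad(r>0).
\end{equation}
Let $\gamma=\gamma[\mu_-]+\gamma[\mu_+]$ and
$K=K[\mu_-,l_-]+K[\mu_+,l_+]$. Then $\gamma>0$, and $K$ is integrable by
Lemma \ref{lemkernel} below. A small displacement $y$ of the piston obeys,
to first order, $My''+\gamma y'+K*y=\text{source}$. Our stability
condition is

\medskip
\noindent{\bf (L)}\quad
$\displaystyle \cL(z):=Mz^2+\gamma z+\int_0^\infty e^{-zr}K(r)\,dr\neq0$
\quad\emph{whenever} $\operatorname{Re}z\geq0$.
\medskip

\noindent For $\operatorname{Re}z>0$ we shall see that
\begin{equation}\label{coth}
\frac{\cL(z)}z=Mz-2\sum_\pm\int_0^\infty u^2\mu_\pm'(u)
\coth\Big(\frac{zl_\pm}u\Big)\,du.
\end{equation}
For $M=0$ and a symmetric equilibrium, $\cL(z)=0$ is the dispersion
relation of \cite[Section 4]{CCL}. To state a sufficient condition, let
\[
\cN(m)=\int_0^\infty\Big(u^2|m'|+u\,|(u^4m')'|+|(u^4m')''|\Big)\,du.
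\]

\begin{Prop}\label{propsuff}
Let $M\geq0$ and $X_0\in(0,1)$, and let $m_\pm$ be even Schwartz functions
with $m_\pm'<0$ on $(0,\infty)$. If $\cN(\mu_\pm-m_\pm)$ are small enough,
then {\bf (L)} holds.
\end{Prop}

\begin{Ex}\label{exmax}
Let $m_\pm$ be Maxwellians with the same pressure and arbitrary
temperatures. Let $\chi$ be a Gevrey function with values in $[0,1]$, equal
to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put
\[
\mu_\pm(v)=c_\pm\,m_\pm(v)\,\big(1-\chi(|v|/s)\big)\,\chi(s|v|),
\]
where the constants $c_\pm$ restore the original pressure. As $s\to0$ we
have $c_\pm\to1$ and $\cN(\mu_\pm-m_\pm)\to0$. So, whatever the mass and the
position of the piston, Maxwellians cut off at sufficiently small and
sufficiently large speeds satisfy \eqref{cutoff} and {\bf (L)}.
\end{Ex}

\subsection{Nonlinear damping}

\begin{Thm}[The piston comes to rest]\label{thmmain}
Let $M\geq0$, $1<\sigma<2$ and $\lambda>0$. Let $(X_0,\mu_\pm)$ be an
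equilibrium satisfying \eqref{cutoff} and {\bf (L)}. There are positive
constants $\delta_0,c,C$ and $C_k$ $(k\geq0)$ such that, for all admissible
data with
\[
\delta:=[\varphi_-]_{\sigma,\lambda}+[\varphi_+]_{\sigma,\lambda}
+[E|_{t\geq0}]_{\sigma,\lambda}\leq\delta_0,
\]
the problem \eqref{gas}, \eqref{newton}, \eqref{past} has a unique global
smooth solution. Moreover:

\smallskip\noindent$\bullet$ There is $X_\infty$, with
$|X_\infty-X_0|\leq C\delta$, such that for all $k\geq0$ and $t\geq0$,
\begin{equation}\label{convX}
\big|\pa_t^k\big(X(t)-X_\infty\big)\big|\leq C_k\,\delta\,e^{-ct^{1/\sigma}}.
\end{equation}

\noindent$\bullet$ Let $\ell_\pm^\infty$ be the limits of $\ell_\pm$. There
are functions $f^\infty_\pm(x,v)$, $2\ell^\infty_\pm$-periodic in $x$, with
$[f_\pm^\infty-\mu_\pm]_{\sigma,c}\leq C\delta$, such that for $t\geq0$,
\begin{equation}\label{convf}
\sup_{x,v}\big|f_\pm(t,x,v)-f_\pm^\infty(x-vt,v)\big|
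\leq C\delta\,e^{-ct^{1/\sigma}}.
\end{equation}
In particular $f_\pm(t)$ converges weakly to the spatial average
$\mu_\pm^\infty(v)$ of $f_\pm^\infty$.

\smallskip\noindent$\bullet$ The profiles $\mu^\infty_\pm$ are even and have
the same pressure $P_\infty$, and
\begin{equation}\label{adiabatic}
\big|P_\infty(\ell_\pm^\infty)^3-\bar P_\pm\,l_\pm^3\big|\leq C\delta^2,
\qquad \bar P_\pm=\frac1{l_\pm}\int_0^{l_\pm}\!\!\int_\R v^2f_\pm(0,x,v)\,dv\,dx.
\end{equation}
\end{Thm}

\subsection{Comments}\

\smallskip\noindent$\bullet$ No monotonicity of the profiles is required,
and no symmetry between the chambers. The profiles of Example \ref{exmax}
are not monotone, so the result of \cite{CCL} does not give even their
Lyapunov stability.

\smallskip\noindent$\bullet$ If {\bf (L)} fails at $z$, the linearized
equation has the nondecaying solution $e^{zt}$. This can happen for monotone
profiles. Indeed, by \eqref{coth}, $\cL(i\xi)+M\xi^2$ is real for small real
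$\xi$, and it does not depend on $M$. Since $\cL(0)>0$, the function $\cL$
has an imaginary zero if $\mu_\pm$ are fixed and $M$ is large.

\smallskip\noindent$\bullet$ The exponent $1/\sigma$ is the one which phase
mixing gives for the pressure on a clamped piston. The nonlinear coupling
does not lower it.

\smallskip\noindent$\bullet$ Formula \eqref{adiabatic} is the adiabatic law
of a one-dimensional gas. It predicts the final position from the data:
\[
\frac{X_\infty}{1-X_\infty}=\Big(\frac{\bar P_-}{\bar P_+}\Big)^{1/3}
\frac{X_0}{1-X_0}+O(\delta^2).
\]

\subsection{Main ingredients}\label{sub:ingredients}

We use three principles due to Mouhot and Villani \cite{MV}: regularity
should be measured relative to free motion, such regularity can be traded
for decay, and echoes are manageable because they come with a delay. As in
\cite{BMM,GNR}, the delay is exploited through a Gevrey radius which
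decreases in time. Commuting vector fields are a familiar tool for phase
mixing, see for instance \cite{CLN}. The following points are specific to
the piston.

\smallskip\noindent$\bullet$ The usual field $t\pa_x+\pa_v$ is not tangent to
the boundary. We replace it by the generator $S$ of the symmetry which
slows down time and all velocities. On the trajectory of the piston it acts
as $t\pa_t$, and it does not involve the unknown $X_\infty$.

\smallskip\noindent$\bullet$ For $n\lesssim t^{1/\sigma}$ we control $S^nX$
by an adiabatic expansion of the pressure, truncated at an optimal order as
in Neishtadt's averaging theorem \cite{Neishtadt}.

\smallskip\noindent$\bullet$ For $n$ between $t^{1/\sigma}$ and slightly more
than $t$, we show that $S^nX$ solves the linearized equation up to a small
error. Condition {\bf (L)} is used here, and so is, in an essential way, the
restriction $\sigma<2$.

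\smallskip\noindent$\bullet$ For larger $n$, our norms forget the past in
less than one flight across the chamber, and \eqref{newton} behaves like an
ordinary differential equation.

\section{Linear theory}\label{sec:linear}

In this section $m$ is a Schwartz function and $l$ ranges in a compact subset
of $(0,\infty)$. We write $(K*y)(t)=\int_0^\infty K(r)\,y(t-r)\,dr$.

\begin{Lem}\label{lemkernel}
One has $|\gamma[m]|+\|K[m,l]\|_{L^1}\leq C\cN(m)$ and
$\int_0^\infty K[m,l]\,dr=\frac6l\int_0^\infty u^2m\,du$, and the map
$l\mapsto K[m,l]$ is continuous into $L^1$. If $y$ is smooth and vanishes
near $-\infty$, or if $y(t)=e^{zt}$ with $\operatorname{Re}z>0$, then
\begin{equation}\label{kicks}
-2\int_0^\infty u^2m'(u)\Big[y'(t)+2\sum_{k\geq1}y'\Big(t-\frac{2kl}u\Big)\Big]du
=\gamma[m]\,y'(t)+(K[m,l]*y)(t).
\end{equation}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemkernel}]
The function $\Psi=(u^4m')'$ has integral zero on $(0,\infty)$. Comparing a
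Riemann sum with the integral gives
$|K[m,l](r)|\leq4r^{-2}\|\Psi'\|_{L^1}$. Also
\[
\int_0^1|K[m,l]|\,dr\leq\sum_{k\geq1}\frac2{kl}\int_{2kl}^\infty|\Psi|\,du
\leq C\int_0^\infty u|\Psi|\,du.
\]
This proves the bound. Continuity follows from
$K[m,l](r)=l^{-2}K[m,1](r/l)$.

The substitutions $r=2kl/u$ turn the contribution of the sum in
\eqref{kicks} into $\Gamma*y'$, where
\[
\Gamma(r)=-\frac4r\sum_{k\geq1}(u^3m')\Big|_{u=2kl/r}.
\]
We have $\Gamma'=K[m,l]$, $\Gamma(0^+)=0$ and
$\Gamma(\infty)=-\frac2l\int_0^\infty u^3m'\,du$. The remaining claims follow
by integration by parts.
\end{proof}

The choice $y=e^{zt}$ in \eqref{kicks} gives \eqref{coth}. From now on we
put $d=2$ if $M>0$, and $d=1$ if $M=0$.

\begin{Lem}\label{lemresolvent}
Assume {\bf (L)}. If $y$ is smooth on $(-\infty,t]$ and vanishes near
$-\infty$, then
\[
\sum_{k=0}^d|y^{(k)}(t)|\leq C\sup_{\tau\leq t}
\big|My''+\gamma y'+K*y\big|(\tau).
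\]
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemresolvent}]
We use the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}: if
$J\in L^1(0,\infty)$ and its Laplace transform satisfies $1+\hat J\neq0$ on
$\operatorname{Re}z\geq0$, then the Volterra equation $V+J*V=e$ is solved by
$V=e+J_1*e$, for some $J_1\in L^1(0,\infty)$.

The roots of $p(z)=Mz^2+\gamma z+1$ have negative real part. Let $G$ be the
causal fundamental solution of $p(\pa_t)$, and $V=p(\pa_t)y$. Then $y=G*V$,
and $|y^{(k)}(t)|\leq C\sup_{\tau\leq t}|V|$ for $k\leq d$. Moreover
$My''+\gamma y'+K*y=V+J*V$ with $J=K*G-G$, and $1+\hat J=\cL/p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsuff}]
Let $\cL_m$ be the function $\cL$ associated with $m_\pm$. It is continuous
on $\operatorname{Re}z\geq0$, and $\cL_m(0)>0$. Since
\[
\operatorname{Re}\coth(a+ib)=\frac{\sinh a\,\cosh a}{\sinh^2a+\sin^2b},
\]
formula \eqref{coth} gives $\operatorname{Re}(\cL_m(z)/z)>0$ for
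$\operatorname{Re}z>0$. Now let $z=s+i\xi$, with $\xi\neq0$ fixed and
$s\downarrow0$. On the interval $\big|u-|\xi|l/\pi\big|\leq s$ we have
$\operatorname{Re}\coth(zl/u)\geq c/s$. Hence
$\operatorname{Re}(\cL_m(z)/z)$ stays bounded below by a positive constant,
and $\cL_m(i\xi)\neq0$. As $|Mz^2+\gamma z|\geq\gamma|z|$ on the half-plane,
it follows that $|\cL_m|\geq c(1+|z|)$ there. By Lemma \ref{lemkernel},
$|\cL-\cL_m|\leq C(1+|z|)\sum_\pm\cN(\mu_\pm-m_\pm)$, which concludes the
proof.
\end{proof}

\section{Local in time theory}\label{sec:local}

For the rest of the paper we translate time, so that the release begins at
$t_0=2+8/v_1$ instead of $0$. We set
\[
I=[v_1/2,\,2v_2],\qquad \Delta=\frac{\min(l_-,l_+)}{4v_2},\qquad W=X'.
\]

\subsection{Unfolding}

We extend $f$ by $f(t,-x,-v)=f(t,x,v)$, and define, for $-1\leq\theta\leq1$
and $u>0$,
\[
g(t,\theta,u)=f(t,\theta\ell,u+\theta\ell'),\qquad h=g-\mu(u).
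\]
Then \eqref{gas} becomes
\begin{equation}\label{eqg}
\ell\,\pa_tg+u\,\pa_\theta g=(u\ell'+\theta\ell\ell'')\,\pa_ug,\qquad
g|_{\theta=1}=g|_{\theta=-1},
\end{equation}
and the pressure is $P=P_0+2\int u^2h(t,1,u)\,du$.

\begin{Lem}\label{lemwall}
Let $\ell$ be smooth on $(-\infty,T]$ and equal to $l$ for $t\leq t_0$. If
$\int(|\ell'|+|\ell''|)\,dt$ is below a fixed small constant, then
\eqref{gas} has a unique smooth solution with the prescribed past. The
function $h$ is supported in $3v_1/4\leq u\leq3v_2/2$, and for $v>\ell'(t)$,
\begin{equation}\label{trace}
f(t,\ell(t),v)=\mu(v)+1_I(v)\,h\Big(t-\frac{\ell(t)}v,0,v\Big).
\end{equation}
For $v\in I$ the delay $\ell(t)/v$ lies in $[\Delta,t_0/2]$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemwall}]
The characteristics of \eqref{eqg} are given by $\dot\theta=u/\ell$ and
$\dot u=-u\ell'/\ell-\theta\ell''$, with $\theta$ taken modulo $2$. Along
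those which meet $\{u\in I\}$, the total variation of $u$ is small. So the
characteristics issued from $v_1\leq u\leq v_2$ fill a band contained in
$3v_1/4\leq u\leq3v_2/2$. We transport the data in this band, and set
$g=\mu(0)$ below it and $g=0$ above it. The characteristics cross
$\theta=\pm1$ transversally, and the duration of a crossing is bounded
below. By induction on the number of crossings, $g$ is smooth up to
$\theta=\pm1$. It is constant for small $u$, so it defines a smooth $f$.
Uniqueness follows from the conservation of $\iint f^2\,dx\,dv$. Formula
\eqref{trace} is obtained by following a particle back to the fixed wall.
\end{proof}

\subsection{Continuation}

We insert \eqref{trace} in \eqref{newton}. Since $\mu$ is constant near $0$,
we obtain
\begin{equation}\label{ode}
MX''+\gamma W=a_0+a_1W+(b_2+a_2)W^2+b_3W^3+E.
\end{equation}
Here $b_2,b_3$ are constants, and $a_k=a_k(t,X)$ is a linear combination,
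with constant coefficients, of the two integrals
\begin{equation}\label{ak}
\int_Iu^{3-k}\,h_\pm\Big(t-\frac{\ell_\pm}u,0,u\Big)\frac{du}u,
\qquad \ell_-=X,\quad\ell_+=1-X.
\end{equation}

\begin{Lem}\label{lemlocal}
There is $\eta_0>0$ such that the following holds for $\delta\leq\eta_0$.
Consider a smooth solution on $(-\infty,T)$, where $t_0\leq T<\infty$, with
\[
\int_{-\infty}^T(|X'|+|X''|)\,dt+\sup|h_-|+\sup|h_+|\leq\eta_0.
\]

(i) The solution extends smoothly beyond $T$, and any two smooth extensions
agree near $T$.

(ii) If $T\leq T_0$, and $|X^{(j)}|\leq B_j$ for all $j\geq1$, then
$|\pa_t^k(X-X_0)|\leq C\delta$ on $(-\infty,T)$, where $C$ depends on $k$,
$T_0$ and $(B_j)$, but not on the solution.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemlocal}]
(i) For $t<T+\Delta$ and $X$ in a fixed neighborhood of $X_0$, the functions
$a_k(t,X)$ are smooth, of size $O(\eta_0)$, and determined by the solution
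before time $T$. If $M>0$, \eqref{ode} is then a second-order differential
equation. If $M=0$, the implicit function theorem solves it for small $W$,
and it is a first-order equation. In both cases $X$ satisfies it before $T$,
and so continues smoothly and uniquely. Lemma \ref{lemwall} then continues
$f_\pm$. Any other smooth extension satisfies the same equation near $T$,
again by Lemma \ref{lemwall}.

(ii) We proceed by time steps of length $\Delta$. Suppose that all
derivatives of $X-X_0$ are $O(\delta)$ up to time $\tau$. Then $h$ solves a
linear transport equation with bounded coefficients, whose source and data
are $O(\delta)$ in every $C^k$ norm. Differentiating it in $t$ and $u$, we
find that $h$ and these derivatives are $O(\delta)$ up to time $\tau$. So the
$a_k$ are $O(\delta)$ in every $C^k$ norm up to time $\tau+\Delta$. On this
interval \eqref{ode} gives $|W'|\leq C(|W|+\delta)$ if $M>0$, and
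$|W|\leq C\delta$ if $M=0$. Thus $W=O(\delta)$, and the higher derivatives
are bounded by differentiating \eqref{ode}.
\end{proof}

\section{Gevrey norms}\label{sec:norms}

\subsection{Vector fields and weights}

We work on $t\geq t_0/2$, $u\in I$, with
\[
A=u^{-1}\pa_t,\qquad S=t\pa_t-u\pa_u,\qquad Z^\alpha=A^{\alpha_1}S^{\alpha_2}.
\]
In the coordinates $\zeta=tu\geq2$ and $y=-\log u$ we have $A=\pa_\zeta$ and
$S=\pa_y$. These fields commute with each other and with $\pa_\theta$, and
preserve the boundary condition in \eqref{eqg}. Note that
$u\pa_u=\zeta A-S$ commutes with $S$. Equation \eqref{eqg} reads
\begin{equation}\label{eqh}
(\pa_\theta+\ell A)h=q\,u\pa_ug,\qquad q=A\ell+\theta\ell A^2\ell.
\end{equation}

With a constant $\Lambda\geq e$ chosen below, let
\[
\kappa=\frac{2-\sigma}8,\qquad
\om_n(t)=n!^\sigma\,\Lambda^n\exp(-nt^{-\kappa}).
\]
Thus $(n+1)^\sigma\leq\om_{n+1}/\om_n\leq\Lambda(n+1)^\sigma$, and
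\begin{equation}\label{gap}
\om_n(\tau)\leq\om_n(t)\,\exp\big(-\kappa n(t-\tau)\,t^{-1-\kappa}\big)
\qquad(1\leq\tau\leq t).
\end{equation}

\begin{Lem}\label{lemleibniz}
For any $r\geq0$,
\begin{gather}
\sum_{0<i<n}\min(i,n-i)^r\binom ni\om_i\,\om_{n-i}\leq C_r\,n^{1-\sigma}\om_n
\qquad(n\geq1),\label{leib1}\\
\sum_{0\leq i\leq n}(1+i)^r(1+n-i)^r\binom ni\om_i\,\om_{n-i}
\leq C_r(1+n)^r\om_n.\label{leib2}
\end{gather}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemleibniz}]
We have $\binom ni\om_i\om_{n-i}=\binom ni^{1-\sigma}\om_n$, and
$\binom ni\geq\frac ni\,2^{i-1}$ for $1\leq i\leq n/2$. This gives
\eqref{leib1}, which implies \eqref{leib2}.
\end{proof}

At a given time $t$ we define
\[
\|G\|_r=\sup_\alpha\ \sup_{|\theta|\leq1,\ u\in I}\
\frac{|Z^\alpha G(t,\theta,u)|}{(1+|\alpha|)^r\,\om_{|\alpha|}(t)},
\qquad \|G\|=\|G\|_4.
\]
By \eqref{leib2}, $\|GG'\|_r\leq C_r\|G\|_r\|G'\|_r$. We also have
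$\|AG\|_{r+2}+\|SG\|_{r+2}\leq C_r\|G\|_r$, and
\[
\|\zeta\|\leq Ct,\qquad\|\zeta^{-1}\|\leq C,\qquad\|u^p\|\leq C^{1+|p|}.
\]
Gevrey classes are stable under analytic changes of variables. So we can
fix $\Lambda$, depending on $\sigma,\lambda,v_1,v_2,X_0$, in such a way that
\begin{equation}\label{data}
\|\mu\|+\|\mu'\|\leq C,\qquad
\sup_{t_0/2\leq t\leq t_0}\|h\|\leq C\delta,\qquad
|S^nE|\leq C\delta\,t^{-2}\om_n\quad(t\geq t_0).
\end{equation}

On functions of $t$ alone, $S=t\pa_t$. For $i\geq1$ the operators
$t^i\pa_t^i$ and $S^i$ are combinations of $S^k$ and of $t^k\pa_t^k$
respectively, with $1\leq k\leq i$. The coefficients are Stirling numbers,
and in both cases their moduli are bounded by the Lah numbers
$\binom{i-1}{k-1}\frac{i!}{k!}$.

\begin{Lem}\label{lemtime}
Let $V=V(t)$ satisfy $|S^kV|\leq a(1+k)^4\om_k$ for all $k\geq1$. Then, for
$\alpha\neq0$ and $i\geq1$,
\[
|Z^\alpha V|\leq a(1+|\alpha|)^4\om_{|\alpha|},\qquad
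|V^{(i)}|\leq Ca\,(4\Lambda/t)^i\,i!^\sigma.
\]
If $G$ is supported in $u\in I$, then
$\big\|\iint G\,d\theta\,\frac{du}u\big\|\leq C\|G\|$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemtime}]
Since $\om_{k+j}\leq\om_{i+j}\,k!/i!$ for $k\leq i$, we have
$|t^i\pa_t^iS^jV|\leq2^ia(1+i+j)^4\om_{i+j}$ when $i+j\geq1$. Both bounds
follow, because $A^i=\zeta^{-i}t^i\pa_t^i$ and $\zeta\geq2$. The last claim
holds because $S$ commutes with integration against $du/u$.
\end{proof}

\subsection{The bootstrap hypothesis}

For $n\geq1$ we write $X_n=S^nX$ and $\ell_n=S^n\ell$. Let $\eps\geq\delta$
be a small parameter. We say that $\mathbf{(H}_T\mathbf)$ holds if the
solution is smooth on $(-\infty,T]$, and if for all $n\geq1$,
\begin{equation}\label{boot}
|X_n(t)|\leq\eps\,t^{-2}\,\om_n(t)\qquad(t_0\leq t\leq T).
\end{equation}
Constants will never depend on $t,T,n,\eps,\delta$. The words ``$\eps$
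small'' and ``$t$ large'' refer to thresholds with the same property.

Hypothesis \eqref{boot} implies
$|X-X_0|+\int(|X'|+|X''|)\,dt\leq C\eps$, so Lemma \ref{lemwall} applies. Put
$(S)_k=S(S-1)\cdots(S-k+1)$. For fixed $k\geq1$ we have
$t^kS^nX^{(k)}=(S-k)^n(S)_kX$ and $t^k\pa_t^kS^nX=(S)_kS^nX$. Hence
\eqref{leib1} gives, for $n\geq0$,
\begin{equation}\label{commute}
\big|t^kS^nX^{(k)}-X_{n+k}\big|+\big|t^k\pa_t^kS^nX-X_{n+k}\big|
\leq C_k(1+n)^{1-\sigma}\eps\,t^{-2}\om_{n+k}.
\end{equation}
This uses \eqref{boot} only at orders less than $n+k$. Using it at order
$n+k$ as well,
\begin{equation}\label{derX}
|S^nX^{(k)}|+|\pa_t^kS^nX|\leq C_k\,\eps\,t^{-2-k}\om_{n+k}.
\end{equation}

\subsection{Transport estimate}

\begin{Prop}\label{proptransport}
If $\mathbf{(H}_T\mathbf)$ holds and $\eps$ is small, then
$\|h\|\leq C\eps$ for $t_0/2\leq t\leq T$.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{proptransport}]
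We write \eqref{eqh} as
\[
\cT h=q\,u\mu',\qquad \cT=\pa_\theta+(\ell-\zeta q)A+qS.
\]
The operator $\cT$ is $\ell/u$ times the time derivative along
characteristics. Since
$\zeta q=\ell_1+\theta\ell\,\zeta^{-1}(\ell_2-\ell_1)$ and
$\om_{k+2}\leq C(1+k)^4\om_k$, Lemma \ref{lemtime} gives
$\|\zeta q\|+\|q\|\leq C\eps t^{-2}$. So the derivatives of order $k\geq1$ of
the coefficients of $\cT$ are bounded by $C\eps t^{-2}(1+k)^4\om_k$.

Let $Q_N<\infty$ be the supremum over $t_0/2\leq t\leq T$ of the quantity
which defines $\|h\|$, restricted to $|\alpha|\leq N$. For $|\alpha|=n\leq N$,
the commutator $[Z^\alpha,\cT]h$ is bounded by
\[
C\eps t^{-2}Q_N\sum_{k=1}^n\binom nk(1+k)^4(2+n-k)^4\om_k\,\om_{n+1-k}
\leq C\eps t^{-2}Q_N\,n\,(1+n)^4\om_n,
\]
by \eqref{leib1} applied with $n+1$. Therefore
$|\cT Z^\alpha h|\leq C\eps t^{-2}(1+nQ_N)(1+n)^4\om_n$. We integrate along
characteristics, using \eqref{data} and
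$nt^{-2}\om_n\leq\kappa^{-1}\pa_t\om_n$. This yields
$Q_N\leq C\delta+C\eps+C\eps Q_N$, uniformly in $N$.
\end{proof}

\section{Regularity and decay}\label{sec:decay}

Taken by itself, \eqref{boot} gives only polynomial decay of each derivative
of $X$. Together with the equations it gives much more. We shall use the
rescaled Bernoulli polynomials, defined by
\[
\beta_0=1,\qquad\beta_j'=\beta_{j-1},\qquad\int_{-1}^1\beta_j\,d\theta=0
\quad(j\geq1).
\]
Thus $\beta_1=\theta$, $|\beta_j|\leq2^j$ on $[-1,1]$, and
$\beta_j(1)=\beta_j(-1)$ for $j\neq1$.

\begin{Prop}[Low derivatives]\label{propdecay}
There are $c,c_1>0$ with the following property. If
$\mathbf{(H}_T\mathbf)$ holds, $\eps$ is small and $t\leq T$ is large, then
for $1\leq n\leq c_1t^{1/\sigma}$,
\[
|X^{(n)}(t)|\leq C\eps\,e^{-ct^{1/\sigma}},\qquad
|X_n(t)|\leq\tfrac12\,\eps\,t^{-2}\om_n(t).
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{propdecay}]
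{\bf Step 1:} \emph{Expansion of the pressure.} Let $\pa=\ell\,\pa_t$, and
\[
U_j=\iint u^{2-j}\beta_j\,h\,d\theta\,du,\qquad F_j=\ell'V_j+\ell''\tilde V_j,
\]
where
\[
V_j=\iint u^{3-j}\beta_j\,\pa_ug\,d\theta\,du,\qquad
\tilde V_j=\ell\iint u^{2-j}\theta\beta_j\,\pa_ug\,d\theta\,du.
\]
We write $\pa_ug=\mu'+\pa_uh$ and integrate the second term by parts. Then
Lemma \ref{lemtime} and Proposition \ref{proptransport} give
\[
\|U_j\|\leq C^{j+1}\eps,\qquad\|V_j\|+\|\tilde V_j\|\leq C^{j+1},\qquad
V_0=-3(P_0+U_0).
\]
Integrating \eqref{eqg} against $u^{2-j}\beta_j$, we find
\begin{equation}\label{moments}
\pa U_0=F_0,\qquad P-P_0=U_0+F_1-\pa U_1,\qquad
U_{j-1}=\pa U_j-F_j\quad(j\geq2).
\end{equation}
Consequently, for every $N\geq1$,
\begin{equation}\label{expansion}
\pa P=\sum_{j=0}^N\pa^jF_j-\pa^{N+1}U_N.
\end{equation}

\noindent{\bf Step 2:} \emph{A truncated norm.} Let $R\geq1$; in this step
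and the next, $C$ is independent of $R$. Let $N$ be the largest integer with
$8\Lambda R(2N+2)^\sigma\leq t$. For $p\leq2N+2$ and a function $\psi$ of
time, put
\[
|\psi|_p=\max_{0\leq k\leq p}R^k|\psi^{(k)}(t)|.
\]
By Lemma \ref{lemtime} and the inequality
$\binom ki\,i!^\sigma\leq k^{\sigma i}$, any $V=V(t)$ satisfies
\[
|V\psi|_p\leq C\|V\|\,|\psi|_p\sum_{i\geq0}
\Big(\frac{4\Lambda Rp^\sigma}t\Big)^i\leq C\|V\|\,|\psi|_p.
\]
In particular $|V|_p\leq C\|V\|$, and $|\pa\psi|_{p-1}\leq(C/R)\,|\psi|_p$.
Moreover $\|W\|\leq C\eps$ by \eqref{derX}, so that
$R^k|W^{(k)}|\leq C\eps2^{-k}$ for $k\leq2N+2$. Hence
\begin{equation}\label{tail}
|W|_{2N+2}\leq|W|_N+C\eps\,2^{-N}.
\end{equation}

\noindent{\bf Step 3:} \emph{Conclusion.} By Step 2, for $1\leq j\leq N$,
\[
|\pa^jF_j|_N\leq(C/R)^j\,|W|_{2N+2},\qquad
|\pa^{N+1}U_N|_N\leq\eps\,(C/R)^{N+1},
\]
and $|F_0+3P_0\ell'|_N\leq C(\eps+R^{-1})|W|_{2N+2}$. A Neumann series shows
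that $\|\ell^{-1}-l^{-1}\|\leq C\eps$. So for large $R$, \eqref{expansion}
gives
\[
\big|P'+3P_0\,\ell'/l\big|_N\leq C(\eps+R^{-1})|W|_{2N+2}+C\eps\,2^{-N}.
\]
For $t>t_0+1$ we have $MW''=P_-'-P_+'$, and $|W''|_N\leq R^{-2}|W|_{N+2}$.
Using \eqref{tail}, we obtain
\[
3P_0\Big(\frac1{l_-}+\frac1{l_+}\Big)|W|_N
\leq C(\eps+R^{-1})|W|_N+C\eps\,2^{-N}.
\]
We now fix $R$ large. For small $\eps$ it follows that
$|W|_N\leq C\eps2^{-N}$. Since $N\geq ct^{1/\sigma}$ for large $t$, this is the
first claim.

For $n\leq N$, the bound by Lah numbers and $n!/k!\leq t^{n-k}$ give
\[
|X_n|\leq C\eps\,2^{-N}(2t)^n\leq C\eps\,2^{-N}
\Big(\frac{2e^\sigma t}{n^\sigma}\Big)^n\om_n.
\]
If $n=xt^{1/\sigma}$, the $n$th power equals
$\exp\big(t^{1/\sigma}x\log(2e^\sigma x^{-\sigma})\big)$. This is at most
$2^{N/2}$ when $x\leq c_1$ and $c_1$ is small. The second claim follows for
large $t$.
\end{proof}

\section{Control of the echoes}\label{sec:echo}

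\subsection{Qualitative discussion}

This subsection is only a guide to the estimates. At time $t$, derivatives
of order $n$ detect oscillations of the piston with frequency about
$n^\sigma/t$. The sum of the impulses received by a particle during a time
$D$ then oscillates, as a function of its speed, with frequency
$Dn^\sigma/t$. The inhomogeneous part of the gas oscillates with frequency
at least of order $t$. An echo requires these two oscillations to cancel, so
its delay is at least of order $t^2/n^\sigma$. On the other hand, by
\eqref{gap}, our norms remember the past only for a time $t^{1+\kappa}/n$.
If $\sigma<2$ and $n$ is not much larger than $t$, the memory is shorter
than the delay, and no echo is seen.

\subsection{Phase mixing}

Throughout this section $\mathbf{(H}_T\mathbf)$ holds, $\eps$ is small, and
$t\leq T$ is large. We freeze the length at $\ell_*=\ell(t)$, and rewrite
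\eqref{eqh} on the time interval $[t/2,t]$ as
\begin{equation}\label{frozen}
\begin{split}
(\pa_\theta+\ell_*A)h={}&(A\ell+\theta\ell_*A^2\ell)\cdot u\pa_ug
-(\ell-\ell_*)\cdot Ag\\
&+\theta A^2\ell\cdot\big[(\ell-\ell_*)\,u\pa_ug\big].
\end{split}
\end{equation}
We write $O(t^{-\infty})$ for a quantity which is $O(t^{-N})$ for every $N$.
By Proposition \ref{propdecay}, each derivative $Z^\alpha$ of fixed order of
$A\ell$, $A^2\ell$ or $\ell-\ell_*$ is $O(\eps t^{-\infty})$ on $[t/2,t]$. So
on this interval, for fixed $\alpha$,
\begin{equation}\label{almostfree}
(\pa_\theta+\ell_*A)Z^\alpha h=O(\eps t^{-\infty}).
\end{equation}
Let $\av G=\frac12\int_{-1}^1G(t,\theta,u)\,d\theta$.

\begin{Lem}\label{lemmixing}
Let $G=Z^\alpha h$. Then $\av{AG}=O(\eps t^{-\infty})$. For every $N$ we have
$\|\av G\|_{C^N(I)}\leq C_{\alpha,N}\,\eps$, and for all $\psi\in C^N(I)$,
\[
\Big|\int_I\psi(u)\,\big(G(t,1,u)-\av G\big)\,du\Big|
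\leq C_{\alpha,N}\,\eps\,t^{-N}\|\psi\|_{C^N(I)}.
\]
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemmixing}]
The first claim follows by averaging \eqref{almostfree}. For the second,
expand $(u\pa_u)^N=(\zeta A-S)^N$. Apart from $(-S)^N$, every term is a
polynomial in $\zeta$ times a derivative which contains $A$, and the first
claim applies to it.

For the third we integrate by parts $N$ times in $\theta$, using
\eqref{almostfree} each time:
\[
G(t,1,u)-\av G=\av{\beta_1\pa_\theta G}
=-\ell_*^N\av{\beta_NA^NG}+O(\eps t^{-\infty})\qquad(N\geq1).
\]
Since $tA=\pa_u+u^{-1}S$, any $G'$ supported in $u\in I$ satisfies
\[
\int_I\psi\,AG'\,du=\frac1t\int_I\big(u^{-1}\psi\,SG'-\psi'\,G'\big)\,du.
\]
We apply this identity $N$ times, and use Proposition \ref{proptransport}.
\end{proof}

\subsection{The response of the gas}

\begin{Prop}\label{propresponse}
Let $\eta>0$. If $\eps$ is small and $t\leq T$ is large, depending on $\eta$,
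then for $\frac12c_1t^{1/\sigma}\leq n\leq t^{1+2\kappa}$,
\[
\big|S^nP+\gamma[\mu]\,\ell_n'+K[\mu,l]*\ell_n\big|(t)
\leq\eta\,\eps\,t^{-3}\om_{n+1}(t).
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{propresponse}]
We have $t^{1/2}\leq n\leq t^2$. A quantity will be called \emph{negligible}
if it is $O(\eps t^{-4}\om_n(t))$. Let $D=t^{1+2\kappa}/n$. Then
$1\leq D\leq t/2$, and
\begin{equation}\label{noecho}
\frac{Dn^\sigma}t=t^{2\kappa}n^{\sigma-1}\leq t^{\sigma-1+4\kappa}=t^{1-4\kappa}.
\end{equation}
By \eqref{gap}, for each fixed $k$,
\begin{equation}\label{forget}
\om_{n+k}(\tau)\leq C_k\,n^{2k}e^{-\kappa t^\kappa/2}\,\om_n(t)
=O(t^{-\infty})\,\om_n(t)\qquad(\tau\leq t-D/2).
\end{equation}
Put $h_i=(S-3)^ih=u^{-3}S^i(u^3h)$ and $g_i=(S-3)^ig$. Then
\begin{equation}\label{SnP}
S^nP=2\int_Iu^2h_n(t,1,u)\,du,\qquad|h_n|\leq C\eps(1+n)^4\om_n.
\end{equation}

\noindent{\bf Step 1:} \emph{Reduction to finitely many terms.} We apply
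$(S-3)^n$ to \eqref{frozen}, expanding each of the three products by
\[
(S-3)^n(F\cdot G)=\sum_{i+j=n}\binom ni\,S^jF\,(S-3)^iG.
\]
In each product, $\|F\|_8\leq C\eps$ and $\|G\|_8\leq Ct$. The terms with
$i,j\geq i_0$ therefore add up to at most
$C\eps\,t\,n^{17}\binom n{i_0}^{1-\sigma}\om_n$. We fix $i_0$, depending only
on $\sigma$, so that this is $O(\eps t^{-5}\om_n)$. The terms with $j<i_0$ are
$O(\eps t^{-\infty}\om_n)$, because then $S^jF=O(\eps t^{-\infty})$. In the
third product the same is true of the terms with $i<i_0$. Thus on $[t/2,t]$,
with $j=n-i$,
\begin{equation}\label{reduced}
\begin{split}
(\pa_\theta+\ell_*A)h_n={}&\sum_{i<i_0}\binom ni
\Big[(A\ell_j+\theta\ell_*A^2\ell_j)\,u\pa_ug_i-\ell_j\,Ag_i\Big]\\
&+O\big(\eps t^{-5}\om_n(t)\big).
\end{split}
\end{equation}

\noindent{\bf Step 2:} \emph{Integration along free trajectories.} Let
$\varpi$ be the $2$-periodic function equal to $1-x$ on $[0,2)$. Consider
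the trajectory
\[
r\longmapsto\big(t-r,\ \varpi(ur/\ell_*),\ u\big),\qquad0\leq r\leq D,
\]
along which $d/dr=-(u/\ell_*)(\pa_\theta+\ell_*A)$. The functions $Z^\alpha g$
are continuous along it, by the boundary condition. By \eqref{almostfree},
$Ag_i$ and $Sg_i$ are constant along it up to $O(t^{-\infty})$, for $i<i_0$.
At time $t-r$ we have $\pa_u=(t-r)A-u^{-1}S$. So on the trajectory,
\[
\pa_ug_i=(\pa_ug_i)(t,1,u)-r\,(Ag_i)(t,1,u)+O(t^{-\infty}).
\]
Let $\chi$ be as in Example \ref{exmax}. We integrate the derivative of
$\chi(r/D)\,h_n$ along the trajectory. The term containing $\chi'$ is
negligible by \eqref{forget} and \eqref{SnP}. By \eqref{reduced}, up to a
negligible error,
\begin{equation}\label{hn}
h_n(t,1,u)=\sum_{i<i_0}\binom ni
\Big[Y_j(u)\,\pa_ug_i-\tilde Y_j(u)\,Ah_i\Big](t,1,u).
\end{equation}
Here
\begin{gather*}
Y_j=\int_0^\infty\chi\Big(\frac rD\Big)\,b_j\,dr,\qquad
\tilde Y_j=\int_0^\infty\chi\Big(\frac rD\Big)
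\Big[r\,b_j+\frac u{\ell_*}\,\ell_j(t-r)\Big]dr,\\
b_j(r,u)=\frac u{\ell_*}\,\ell_j'(t-r)
+\varpi\Big(\frac{ur}{\ell_*}\Big)\,\ell_j''(t-r).
\end{gather*}

\noindent{\bf Step 3:} \emph{Absence of echoes.} Although $\varpi$ is
discontinuous, $Y_j$ and $\tilde Y_j$ are smooth. Indeed, rescaling $r$ shows
that for any smooth $\phi$ with bounded support in $[0,\infty)$,
\[
u\pa_u\int_0^\infty\varpi(ur/\ell_*)\,\phi\,dr
=-\int_0^\infty\varpi(ur/\ell_*)\,(r\phi)'\,dr.
\]
By \eqref{boot} and \eqref{derX},
$|\ell_j^{(k)}|\leq C_k\,\eps\,\om_n(t)\,(n^\sigma/t)^k$ on $[t/2,t]$. With
\eqref{noecho}, this gives
\[
\|Y_j\|_{C^N(I)}+\|\tilde Y_j\|_{C^N(I)}
\leq C_N\,\eps\,\om_n(t)\,t^{2+(1-4\kappa)N}.
\]
We insert \eqref{hn} in \eqref{SnP}. We apply Lemma \ref{lemmixing} to $h_i$
with $\psi=(u^2Y_j)'$, and to $Ah_i$ with $\psi=u^2\tilde Y_j$. Since
$\binom ni\leq t^{2i_0}$, the errors are
$O(\eps\,\om_n(t)\,t^{2i_0+3-4\kappa N})$. They are negligible once $N$ is
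fixed large enough, and so is the contribution of $\av{Ah_i}$. Hence, up to a
negligible error,
\begin{equation}\label{averaged}
S^nP=\sum_{i<i_0}\binom ni\,2\int_Iu^2\,\pa_u\av{g_i}\,Y_j\,du.
\end{equation}

\noindent{\bf Step 4:} \emph{The averaged response.} By \eqref{forget}, the
cutoff in $Y_j$ can be removed at negligible cost; recall that $\ell_j$
vanishes before $t_0$. An integration by parts, in which the jumps of
$\varpi$ are taken into account, gives
\[
\int_0^\infty b_j\,dr=\ell_j'(t)+2\sum_{k\geq1}\ell_j'\Big(t-\frac{2k\ell_*}u\Big).
\]
So, by \eqref{kicks} and up to a negligible error, \eqref{averaged} reads
\[
S^nP=-\sum_{i<i_0}\binom ni
\Big(\gamma[\av{g_i}]\,\ell_j'+K[\av{g_i},\ell_*]*\ell_j\Big)(t).
\]
We use \eqref{boot}, together with \eqref{gap} for $\tau\leq t/2$. Since
$j^\sigma\geq ct$, we get
\[
|\ell_j'(t)|+\sup_{\tau\leq t}|\ell_j(\tau)|
\leq C\eps\,t^{-3}\om_{j+1}(t)+C\eps\,t^{-2}\om_j(t)
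\leq C\eps\,t^{-3}\om_{j+1}(t).
\]
By Lemma \ref{lemmixing}, $\cN(\av{g_i})\leq C$ and
$\cN(\av{g}-\mu)\leq C\eps$. For $1\leq i<i_0$ we have
$\binom ni\om_{j+1}\leq Cn^{1-\sigma}\om_{n+1}$, so by Lemma \ref{lemkernel}
these terms contribute $O(n^{1-\sigma}\eps t^{-3}\om_{n+1})$. In the term
$i=0$ we replace $(\av g,\ell_*)$ by $(\mu,l)$. Since $|\ell_*-l|\leq C\eps$,
Lemma \ref{lemkernel} shows that the error is $o(1)\,\eps t^{-3}\om_{n+1}$ as
$\eps\to0$. This concludes the proof.
\end{proof}

\begin{Cor}[Intermediate derivatives]\label{corecho}
If $\mathbf{(H}_T\mathbf)$ holds, $\eps$ is small and $t\leq T$ is large, then
for $\frac12c_1t^{1/\sigma}\leq n\leq(t/2)^{1+2\kappa}$,
\[
|X_{n+d}(t)|\leq\tfrac12\,\eps\,t^{-2}\om_{n+d}(t).
\]
\end{Cor}

\begin{proof}[Proof of Corollary \ref{corecho}]
Let $e_n=MX_n''+\gamma X_n'+K*X_n$. At each time $\tau\in[t/2,t]$ we apply
$S^n$ to \eqref{newton}, and use Proposition \ref{propresponse} in both
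chambers. If $M>0$ we also use \eqref{commute} with $k=2$, and
$\om_{n+1}\leq Ct^{-1}\om_{n+2}$. We obtain
\[
|e_n(\tau)|\leq C(\eta+n^{1-\sigma})\,\eps\,t^{-2-d}\om_{n+d}(t).
\]
For $\tau\leq t/2$ we have $|e_n(\tau)|\leq C\eps\,\om_{n+2}(t/2)$, so the same
bound holds by \eqref{forget}. Lemma \ref{lemresolvent} now yields
\[
|X_{n+d}(t)|\leq Ct^d\sum_{k\leq d}|X_n^{(k)}(t)|
\leq C(\eta+n^{1-\sigma})\,\eps\,t^{-2}\om_{n+d}(t).
\]
The constant is independent of $\eta$, which we choose small.
\end{proof}

\section{Derivatives of high order}\label{sec:high}

The next estimate is an induction on the order of differentiation. It uses
the full bootstrap hypothesis only in the strict past, which will also allow
us to propagate that hypothesis.

\begin{Prop}[High derivatives]\label{prophigh}
There is $N_1\geq2$ such that the following holds for small $\eps$. Let
$t\geq t_0$ and $n\geq\max\{N_1,(t/2)^{1+2\kappa}\}$. Assume that the solution
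is smooth up to time $t$, that $\mathbf{(H}_{t-\Delta}\mathbf)$ holds, and that
\eqref{boot} holds on $[t_0,t]$ at all orders less than $n+d$. Then
\[
|X_{n+d}(t)|\leq\tfrac12\,\eps\,t^{-2}\om_{n+d}(t).
\]
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prophigh}]
All weights are evaluated at time $t$. Let $\rho=\kappa\Delta\,t^{-1-\kappa}$.

\smallskip\noindent{\bf Step 1:} \emph{The incoming particles.} Consider
$G=u^{3-k}h|_{\theta=0}$ as a function of $(\zeta,y)$. The integrand in
\eqref{ak}, evaluated along the solution, is
\[
H(\zeta,y)=G\big(\zeta-\ell(\zeta e^y),\,y\big).
\]
Fix $(\zeta,y_0)$ with $\zeta e^{y_0}=t$. The point $(\zeta-\ell(t),y_0)$
corresponds to a time in $[t_0/2,t-\Delta]$. At this point, by Proposition
\ref{proptransport} and \eqref{gap},
\[
|Z^\alpha G|\leq C\eps\,(1+|\alpha|)^4\om_{|\alpha|}\,e^{-\rho|\alpha|}.
\]
Write $\ell(\zeta e^y)=\ell(t)-(y-y_0)\,w(y)$. For $i<n$ we have
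\[
|w^{(i)}(y_0)|=\frac{|\ell_{i+1}(t)|}{i+1}\leq\eps t^{-2}\,\frac{\om_{i+1}}{i+1}.
\]
The last fraction is comparable to $(1+i)^{\sigma-1}\om_i$. So by
\eqref{leib2}, the $i$th derivative of $w^p$ at $y_0$ is bounded by
$(C\eps t^{-2})^p\,\om_{i+1}/(i+1)$, for all $p\geq1$. Taylor's formula in the
first argument of $G$ gives, for $j\leq n$,
\[
S^jH(\zeta,y_0)=\sum_{p=0}^j\binom jp\,\pa_y^{j-p}
\Big[w(y)^p\,(A^pG)\big(\zeta-\ell(t),y\big)\Big]_{y=y_0}.
\]
We expand by Leibniz's formula, and call $m$ the total number of derivatives
on $G$. The terms with $p\geq1$ are bounded by
\[
C\eps\sum_{m=1}^j\binom jm(1+m)^4\om_m\,e^{-\rho m}\,
\frac{\om_{j-m+1}}{j-m+1}\,\sum_{p=1}^m\binom mp(C\eps t^{-2})^p.
\]
For small $\eps$ we have $C\eps t^{-2}\leq\rho/2$, so the inner sum is at most
$C\eps t^{-2}m\,e^{\rho m/2}$. Next,
$\binom jm\frac m{j-m+1}=\binom j{m-1}$ and $\om_m\leq Cm^2\om_{m-1}$. With
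$i=m-1$, the bound becomes
\[
C\eps^2t^{-2}\sum_{i=0}^{j-1}\binom ji(1+i)^6\,\om_i\,\om_{j-i}\,e^{-\rho i/2}.
\]
We separate $i\leq j/2$ from $i>j/2$, use \eqref{leib1}, and add the term
$p=0$. After integration against $du/u$, we find that the coefficients
$a_k(t,X(t))$ in \eqref{ode} satisfy
\[
|S^ja_k|\leq C\eps\,\om_j\Big[t^{-2}+(1+j)^6e^{-\rho j/4}\Big]\qquad(j\leq n).
\]
Our assumption on $n$ implies $t\leq2n$ and
$\rho n\geq c\,n^{\kappa/(1+2\kappa)}$. Hence
\begin{equation}\label{boundak}
|S^ja_k|\leq C\eps(1+j)^6\om_j\quad(j\leq n/2),\qquad
|S^ja_k|\leq C\eps\,t^{-2}\om_j\quad(n/2<j\leq n).
\end{equation}

\noindent{\bf Step 2:} \emph{The equation of the piston.} Let
$B=\eps t^{-3}\om_{n+1}$. We apply $S^n$ to \eqref{ode}. By \eqref{boundak},
\eqref{data} and $t\leq2n$,
\[
|S^na_0|+|S^nE|\leq C\eps\,t^{-2}\om_n\leq Cn^{1-\sigma}B.
\]
In the other terms on the right, $S^nW$ appears with a coefficient
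$O(\eps)$. The lower derivatives satisfy $|S^jW|\leq C\eps t^{-3}\om_{j+1}$ by
\eqref{derX}. By Lemma \ref{lemleibniz} and \eqref{boundak}, all the products
which do not contain $S^nW$ add up to $O(\eps B)$. Thus
\begin{equation}\label{top}
\big|M\,S^nX''+\gamma\,S^nW\big|\leq C(\eps+n^{1-\sigma})B+C\eps\,|S^nW|.
\end{equation}
If $M=0$, we absorb the last term. If $M>0$, then \eqref{boot} is known at
order $n+1$, so $|S^nW|\leq CB$. In that case \eqref{top} gives
$|S^nX''|\leq CB\leq Cn^{1-\sigma}\eps t^{-4}\om_{n+2}$. In both cases
\[
t^d\,|S^nX^{(d)}|\leq C(\eps+n^{1-\sigma})\,\eps\,t^{-2}\om_{n+d}.
\]
By \eqref{commute}, $X_{n+d}$ satisfies the same bound. It remains to take
$N_1$ large and $\eps$ small.
\end{proof}

\section{Global in time estimates}\label{sec:global}

\begin{Prop}\label{propglobal}
There is $C_*\geq1$ such that, for $\delta$ small enough, the solution is
global and unique, and satisfies \eqref{boot} for all $n\geq1$ and
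$t\geq t_0$, with $\eps=C_*\delta$.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{propglobal}]
We may assume $\delta>0$. Fix $\eps_0\leq1$ and $T_0$ such that the results of
Sections \ref{sec:norms} to \ref{sec:high} apply for $\eps\leq\eps_0$, those
which require large times being valid for $t\geq T_0$. We also require that
$(T_0/2)^{1+2\kappa}\geq N_1$ and $c_1T_0^{1/\sigma}\geq4$, and that
$\mathbf{(H}_T\mathbf)$ imply the smallness needed in Lemma \ref{lemlocal}. Let
$\eps=C_*\delta\leq\eps_0$, with $C_*$ to be chosen.

We first claim that $\mathbf{(H}_T\mathbf)$ implies
\begin{equation}\label{improved}
|X_N(t)|\leq\tfrac12\,\eps\,t^{-2}\om_N(t)\qquad(N\geq1,\ t_0\leq t\leq T).
\end{equation}
Suppose $t\geq T_0$. If $N\leq c_1t^{1/\sigma}$ we use Proposition
\ref{propdecay}. Otherwise $n=N-d\geq\frac12c_1t^{1/\sigma}$, and we use
Corollary \ref{corecho} or Proposition \ref{prophigh}, according to the
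position of $n$ relative to $(t/2)^{1+2\kappa}$. Suppose now $t\leq T_0$. Then
Proposition \ref{prophigh} covers $N\geq(T_0/2)^{1+2\kappa}+d$. For the
finitely many remaining $N$, Lemma \ref{lemlocal}(ii) gives
$|X_N|\leq C\delta$. The constant is independent of $C_*$, because $\eps\leq1$.
We choose $C_*$ so large that this implies \eqref{improved}.

Let $T^*\geq t_0$ be the supremum of the times $T$ for which
$\mathbf{(H}_T\mathbf)$ holds, and suppose that $T^*<\infty$. By Lemma
\ref{lemlocal}(i) the solution extends smoothly beyond $T^*$. By continuity
$\mathbf{(H}_{T^*}\mathbf)$ holds, and so does \eqref{improved} up to $T^*$.
Choose an integer
\[
N_2\geq N_1+(T^*+\Delta)^{1+2\kappa}+d.
\]
By continuity again, \eqref{boot} holds at all orders up to $N_2$ on some
interval $[t_0,T']$, with $T^*<T'\leq T^*+\Delta$. Proposition \ref{prophigh}
and an induction on the order extend it to all orders on that interval. So
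$\mathbf{(H}_{T'}\mathbf)$ holds, which is a contradiction. Thus $T^*=\infty$.
Uniqueness follows from Lemma \ref{lemlocal}(i), which applies to our
solution at every time.
\end{proof}

\section{Convergence in large time}\label{sec:conv}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Existence and uniqueness are given by Proposition \ref{propglobal}. For each
fixed $k\geq1$, Proposition \ref{propdecay} gives
$|X^{(k)}|\leq C\delta e^{-ct^{1/\sigma}}$ for large $t$, while \eqref{derX}
covers bounded times. This proves the existence of $X_\infty$, and
\eqref{convX}. Here and below we decrease $c$ to absorb powers of $t$.

By \eqref{eqh}, \eqref{convX} and Proposition \ref{proptransport},
\[
\big|(\pa_\theta+\ell^\infty A)h\big|\leq C\delta\,e^{-ct^{1/\sigma}}.
\]
We regard $h$ as a function of $(\theta,\zeta,y)$, and integrate forward along
the characteristics of $\pa_\theta+\ell^\infty\pa_\zeta$. It follows that
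\[
F(\zeta,y)=\lim_{k\to\infty}h(0,\zeta+2k\ell^\infty,y)
\]
exists, that it is $2\ell^\infty$-periodic in $\zeta$, and that
\[
\big|h(\theta,\zeta,y)-F(\zeta-\ell^\infty\theta,y)\big|
\leq C\delta\,e^{-ct^{1/\sigma}}.
\]
The bounds
$|Z^\alpha h|\leq C\delta(1+|\alpha|)^4\Lambda^{|\alpha|}|\alpha|!^\sigma$
pass to $F$, by the Arzel\`a--Ascoli theorem. Define
$f^\infty(x,v)=\mu(v)+F(-x,-\log v)$ for $v>0$, and extend it by
$f^\infty(-x,-v)=f^\infty(x,v)$. Then $f^\infty-\mu$ is supported in
$|v|\in I$, and $[f^\infty-\mu]_{\sigma,c}\leq C\delta$. We have shown that
\[
\big|g(t,\theta,u)-f^\infty(\theta\ell^\infty-ut,u)\big|
\leq C\delta\,e^{-ct^{1/\sigma}}.
\]
If $x=\theta\ell$ and $v=u+\theta\ell'$, the points
$(\theta\ell^\infty-ut,u)$ and $(x-vt,v)$ are at distance
$O(\delta te^{-ct^{1/\sigma}})$. This proves \eqref{convf}; undoing the
translation of time only shears $f^\infty$.

Weak convergence follows from the Riemann--Lebesgue lemma. So does the
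convergence of $P(t)$, and of $\bar P(t)=P_0+U_0(t)=\iint u^2g\,d\theta\,du$,
to $2\int_0^\infty u^2\mu^\infty\,du$. Since $X''\to0$, equation
\eqref{newton} shows that the two limit pressures are equal. Finally, the
first identity in \eqref{moments} can be written
\[
\frac d{dt}\big(\ell^3\bar P\big)=\ell^2\ell''\,\tilde V_0
=-2\,\ell^3\ell''\iint\theta\,u\,h\,d\theta\,du
=O\big(\delta^2e^{-ct^{1/\sigma}}\big).
\]
Integration from $t_0$ to $\infty$ gives \eqref{adiabatic}.
\end{proof}

\section{Beyond mechanical equilibrium}\label{sec:beyond}

Theorem \ref{thmmain} leaves each gas close to its original profile, however
different the two temperatures are. So in this regime the macroscopic
equations produce mechanical equilibrium and nothing more. The theorem makes
no assertion about the system of finitely many particles, in which
fluctuations are expected to conduct heat on a longer time scale.

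Both cutoffs in \eqref{cutoff} are used in the proof. The upper one provides
the minimal flight time $\Delta$. The lower one hides the grazing
collisions, at which the flow is not smooth. Maxwellians without cutoff are
therefore not covered. We also do not know whether the restriction
$\sigma<2$ is sharp, nor what becomes of the undamped linear oscillations
which exist when $\cL$ vanishes on the imaginary axis.

\end{document}
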